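\documentclass[reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\area}{area}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Thm]{Definition}
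\newtheorem{Remark}[Thm]{Remark}

\title[Elliptic closed geodesics and structural stability]{Elliptic closed geodesics and structural stability\\ beyond the $C^2$ topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $0<\alpha<1/2$, a smooth Riemannian metric on a closed surface either has an Anosov geodesic flow or is a $C^{2,\alpha}$ limit of smooth metrics with an elliptic closed geodesic. This establishes the stability conjecture for geodesic flows of closed surfaces in the $C^{2,\alpha}$ topology. The same method extends Newhouse's dichotomy for area-preserving diffeomorphisms from the $C^1$ to the $C^{1,\alpha}$ topology. The proofs replace Franks' lemma with a fixed point argument, in which the perturbation travels together with the closed orbit.

\tableofcontents
\end{abstract}

\maketitle

\section{Introduction}
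\label{s:intro}

Let $M$ be a closed connected surface, orientable or not, and $g$ a Riemannian metric on it with geodesic flow $\phi_t:SM\to SM$. Metrics and diffeomorphisms are $C^\infty$ unless we say otherwise. A closed geodesic is \emph{hyperbolic} when its Floquet multipliers lie off the unit circle, and \emph{elliptic} when they are not real. If $\phi_t$ is Anosov, every closed geodesic is hyperbolic, and the flow is ergodic and structurally stable \cite{Ano67}. An elliptic closed geodesic, instead, is generically enclosed by invariant tori. This paper is about the question of whether, up to a small perturbation of the metric, these are the only two possibilities.

On the 2-sphere the question goes back to Poincar\'e \cite{Poi05}, who sought a stable closed geodesic on every convex surface. A non-hyperbolic one exists under pinching conditions on the curvature \cite{BTZ82}, but all the simple closed geodesics of a convex surface can be hyperbolic \cite{Grj79}. The density of the metrics with an elliptic closed geodesic is among the problems of Herman \cite{Her98}. On a general surface, a positive answer implies the geodesic version of the stability conjecture of Palis and Smale \cite{PS70}: a structurally stable geodesic flow is Anosov.

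The known results rest on surfaces of section, and are among the motivations for the work of Contreras--Knieper--Mazzucchelli--Schulz \cite{CKMS22}. Contreras--Oliveira \cite{CO04} found an elliptic closed geodesic for a $C^2$ dense set of metrics on the sphere. Contreras--Mazzucchelli \cite{CM24} proved the stability conjecture on closed surfaces in the $C^2$ topology, and Knieper--Schulz \cite{KS22} deduced that $C^2$ stable ergodicity characterizes the Anosov metrics. The surfaces of section themselves no longer impose any restriction on the topology. Birkhoff sections exist for $C^\infty$ generic Reeb flows \cite{CM22,CDHR22}, and Alves--Mazzucchelli \cite{AM24}, building on \cite{CKMS22}, constructed one for every closed orientable Riemannian surface.

The three applications have nevertheless remained confined to the $C^2$ topology of metrics, which corresponds to the $C^1$ topology of flows. The reason is that they need Franks' lemma \cite{Fra71}, in the geodesic form of Contreras--Paternain \cite{CP02}. This lemma modifies the linearized flow along a closed orbit through a perturbation supported in a very thin tube. Thinness costs nothing in the $C^1$ norm, but it does in every stronger H\"older norm. The theorems of Newhouse \cite{New77}, Ma\~n\'e \cite{Man87}, and Hayashi \cite{Hay97} are $C^1$ statements as well; see \cite{Puj08} for a discussion of the problem in finer topologies.

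Our first main result crosses this threshold. To the best of our knowledge, it was not known for any $\alpha>0$, even for $M=S^2$.

\begin{MainThm}
\label{mt:dichotomy}
Let $0<\alpha<1/2$, and let $(M,g)$ be a closed connected Riemannian surface whose geodesic flow is not Anosov. Then $g$ is a limit, in the $C^{2,\alpha}$ topology, of smooth metrics having an elliptic closed geodesic.
\end{MainThm}

\begin{MainCor}
\label{mc:sphere}
Let $0<\alpha<1/2$. On the sphere, the projective plane, the torus, and the Klein bottle, the metrics with an elliptic closed geodesic form a $C^{2,\alpha}$ open and dense subset of the space of smooth metrics.
\end{MainCor}

\begin{proof}
These surfaces carry no Anosov geodesic flow \cite{Kli74}, and elliptic closed geodesics persist under $C^2$ small perturbations of the metric.
\end{proof}

Our second result contains the stability conjecture. In its statement, $\UU$ stands for a sufficiently small $C^{2,\alpha}$ neighborhood of $g$ in the space of smooth metrics.

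\begin{MainThm}
\label{mt:stability}
Let $0<\alpha<1/2$. For a closed connected Riemannian surface $(M,g)$, the following conditions are equivalent.
\begin{itemize}
\item[(i)] The geodesic flow of $g$ is Anosov.
\item[(ii)] All closed geodesics of all metrics in $\UU$ are hyperbolic.
\item[(iii)] The geodesic flows of all metrics in $\UU$ are orbit equivalent.
\item[(iv)] The geodesic flows of all metrics in $\UU$ are topologically transitive.
\item[(v)] The geodesic flows of all metrics in $\UU$ are ergodic for the Liouville measure.
\end{itemize}
\end{MainThm}

The method is not specific to geodesic flows. Newhouse \cite{New77} proved that a $C^1$ generic area-preserving diffeomorphism of a closed surface is either Anosov or has dense elliptic periodic points. We extend this dichotomy as follows.

\begin{MainThm}
\label{mt:Newhouse}
Let $0<\alpha<1/2$, and let $\varphi$ be a smooth symplectic diffeomorphism of a closed connected symplectic surface $(N,\omega)$. If $\varphi$ is not Anosov, then for every non-empty open set $O\subset N$ it is a $C^{1,\alpha}$ limit of smooth symplectic diffeomorphisms with an elliptic periodic point in $O$. Consequently:
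\begin{itemize}
\item[(i)] A generic element of the $C^{1,\alpha}$ closure of the space of smooth symplectic diffeomorphisms of $N$ is Anosov or has dense elliptic periodic points.
\item[(ii)] The diffeomorphism $\varphi$ is structurally stable under smooth symplectic perturbations that are small in the $C^{1,\alpha}$ topology if and only if it is Anosov.
\end{itemize}
\end{MainThm}

The central step holds in every dimension.

\begin{MainThm}
\label{mt:symplectic}
Let $0<\alpha<1/2$, and let $\varphi$ be a smooth symplectic diffeomorphism of a closed symplectic manifold. Assume that all smooth symplectic diffeomorphisms in a $C^{1,\alpha}$ neighborhood of $\varphi$ have only hyperbolic periodic points. Then the closure of the set of periodic points of $\varphi$ is a uniformly hyperbolic set.
\end{MainThm}

Let us describe the idea. Franks' lemma keeps the closed orbit in place, and for this the tube must be thinner than the distance between different strands of the orbit. That distance can be exponentially small in the period. We let the orbit move instead. To a hyperbolic closed geodesic $\gamma$ we attach a number $\ell$, which is large when the hyperbolicity is weak, and we locate the weakness on an arc of length about $\ell$. For \emph{every} closed curve near $\gamma$ we then build a conformal metric, by solving a Poisson equation, which shifts the curvature in a tube around the corresponding arc of \emph{that} curve. The shape of the tube is governed by $\ell$, no matter how the strands cross or accumulate. A fixed point theorem selects the curves that are geodesics of their own metric. They contain a continuum along which the Morse index changes, so one of them is degenerate.

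Reading hyperbolicity as the invertibility of an operator along orbits goes back to Mather \cite{Mat68} and, in self-adjoint form, to Aubry--MacKay--Baesens \cite{AMB92}. The cutoff argument of Lemma~\ref{l:length} and the Birman--Schwinger type argument of Lemma~\ref{l:index} are borrowed from the theory of Schr\"odinger operators. The passage from uniform hyperbolicity of the closed orbits to the Anosov property is the theorem of \cite{CM24}, and this is where surfaces of section enter.

\begin{Remark}
We do not know whether the theorems hold for $\alpha\geq1/2$, and the $C^3$ and $C^\infty$ versions of Theorem~\ref{mt:dichotomy} are not settled here. The bound on $\alpha$ is used only in the estimate~\eqref{e:force}. The smoothness of the unperturbed system is essential in our proofs, since the constants depend on its higher derivatives.\hfill\qed
\end{Remark}

\subsection{Organization of the paper}
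Section~\ref{s:preliminaries} collects the results that we quote, and a lemma on the Morse index of quadratic forms. Section~\ref{s:geodesics} contains the perturbation result for closed geodesics, and Section~\ref{s:maps} its counterpart for symplectic diffeomorphisms. The main theorems are proved in Section~\ref{s:proofs}.

\section{Preliminaries}
\label{s:preliminaries}

\subsection{Hyperbolicity and genericity}
The following criterion applies, in particular, whenever the recurrent points are dense in $\Lambda$.

\begin{Thm}[\cite{SS74,Sel75,CFS77}]
\label{t:criterion}
Let $\Lambda$ be a compact invariant set of a geodesic flow, respectively of a diffeomorphism, on which the dynamics is chain recurrent. Assume that no non-zero normal Jacobi field along an orbit in $\Lambda$, respectively no non-zero orbit of the differential over $\Lambda$, is bounded for all times. Then $\Lambda$ is uniformly hyperbolic.\hfill\qed
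\end{Thm}

A metric is \emph{Kupka--Smale} when all its closed geodesics, including the iterated ones, are non-degenerate, and the stable and unstable manifolds of its hyperbolic closed orbits intersect transversely.

\begin{Thm}
\label{t:KS}
Let $M$ be a closed connected surface.
\begin{itemize}
\item[(i)] \textnormal{(Contreras--Paternain \cite{CP02})} The Kupka--Smale metrics are $C^\infty$ dense.
\item[(ii)] \textnormal{(Contreras--Mazzucchelli \cite{CM24})} If a metric is Kupka--Smale and the closure of the union of the closed orbits of its geodesic flow is uniformly hyperbolic, then its geodesic flow is Anosov.\hfill\qed
\end{itemize}
\end{Thm}

The first part of the next statement is the smooth closing lemma, due to Asaoka--Irie \cite{AI16} in the Hamiltonian case.

\begin{Thm}
\label{t:closing}
Let $(N,\omega)$ be a closed connected symplectic surface.
\begin{itemize}
\item[(i)] \textnormal{(\cite{CGPZ21,EH21})} The symplectic diffeomorphisms with dense periodic points are $C^\infty$ dense.
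\item[(ii)] \textnormal{(\cite{BV04,Xia06})} If a smooth symplectic diffeomorphism has a compact hyperbolic set of positive area, then it is Anosov.\hfill\qed
\end{itemize}
\end{Thm}

\begin{Thm}[Leray--Schauder \cite{LS34}]
\label{t:LS}
Let $\BB$ be a closed ball centered at the origin of a Banach space, and $\Psi:[0,1]\times\BB\to\frac12\BB$ a continuous map with relatively compact image. Then the set $\{(\tau,\xi)\mid\Psi(\tau,\xi)=\xi\}$ contains a connected subset that meets both $\{\tau=0\}$ and $\{\tau=1\}$.\hfill\qed
\end{Thm}

We include the proof of the following well known fact.

\begin{Lemma}
\label{l:trace}
Let $\gamma$ be a non-hyperbolic prime closed geodesic of $(M,g)$. There is a smooth path of metrics $g_\mu$ with $g_0=g$ such that, for all small $\mu>0$, the curve $\gamma$ is an elliptic closed geodesic of $g_\mu$, and the trace of its linearized Poincar\'e map is strictly monotone in $\mu$. The same holds for a non-hyperbolic periodic point of a symplectic diffeomorphism of a surface.
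\end{Lemma}

\begin{proof}
Choose Fermi coordinates $(t,y)$ near a short arc of $\gamma$ that does not meet the rest of $\gamma$, and a function $u$ supported there and equal to $\frac12\zeta(t)y^2$ near $y=0$, where $\zeta\geq0$ is a bump function. For the metric $e^{2\mu u}g$, the curve $\gamma$ is still a unit-speed geodesic, and the curvature along it is changed by $-\mu\zeta$. If $x_1,x_2$ are the standard solutions of the unperturbed Jacobi equation, the linearized Poincar\'e map becomes $P_\mu=P\exp(\mu B+O(\mu^2))$, where
\[
B=\int\zeta\begin{pmatrix}-x_1x_2&-x_2^2\\ x_1^2&x_1x_2\end{pmatrix}dt .
\]
We have $\det B>0$ by the Cauchy--Schwarz inequality. If $P=\pm I$, then $|\tr P_\mu|=2-\mu^2\det B+O(\mu^3)$. Otherwise the traceless part $P'$ of $P$ is non-zero, and $\det P'\geq0$. The determinant is a Lorentzian form on $\mathfrak{sl}(2,\R)$, and a timelike vector is not orthogonal to a non-zero causal one. Hence $\frac{d}{d\mu}\tr P_\mu|_{\mu=0}=\tr(P'B)\neq0$, and we conclude after possibly replacing $\mu$ with $-\mu$. For a diffeomorphism, compose it with the flow of a Hamiltonian that is supported near one point of the orbit and has a non-degenerate minimum there.
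\end{proof}

\subsection{Local norms}
We shall work with functions of a continuous time $t\in\R$ or of a discrete time $t\in\Z$. The \emph{cells} are the sets $I_j=[j,j+1]$ in the first case and $I_j=\{j\}$ in the second one, where $j\in\Z$. For a vector valued function $w$ and an integer $\ell\geq1$, we set $|w|_j:=\sup_{I_j}|w|$ and
\[
\|w\|_p:=\Big(\sum_{j\in\Z}|w|_j^p\Big)^{1/p},
\qquad
\|w\|_{p,\ell}:=\sup_{i\in\Z}\Big(\sum_{j=i}^{i+\ell-1}|w|_j^p\Big)^{1/p}.
\]
Throughout the paper we write
\[
\Theta:=\ell^{2/3}.
\]
The following relations will be used without further mention:
\begin{gather*}
\sup|w|\leq\|w\|_{3,\ell}\leq\|w\|_{3/2,\ell},
\qquad
\|w_1w_2\|_{3/2,\ell}\leq\|w_1\|_{3,\ell}\|w_2\|_{3,\ell},\\
\|1\|_{3/2,\ell}=\Theta,\qquad \|1\|_{3,\ell}=\Theta^{1/2}=\ell^{1/3}.
\end{gather*}

\subsection{Changing the Morse index}
\label{ss:index}
Let $T\geq10\ell$. Let $\T$ be either $\R/T\Z$ with the Lebesgue measure or $\Z/T\Z$ with the counting measure. We regard the elements of $\CC:=C^0(\T,\R^d)$ as periodic functions, and denote their $L^2$ product on $\T$ by $\langle\cdot,\cdot\rangle$.

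A \emph{window} is a set $\WW$ of $2\ell$ consecutive integers. We say that $f\in\CC$ is \emph{normalized in $\WW$} when it vanishes outside the projection to $\T$ of $\bigcup_{j\in\WW}I_j$, and $\sum_{j\in\WW}|f|_j^{3/2}\leq1$. An interval of length $\ell$ meets at most one translate of the window by a multiple of $T$, and a translated cell is covered by two cells. This and H\"older's inequality give
\begin{equation}
\label{e:normalized}
\|f\|_{3/2,\ell}\leq2,\qquad |\langle w,f\rangle|\leq2\|w\|_{3,\ell}\quad\forall w\in\CC.
\end{equation}

Let $Q$ be a continuous quadratic form on a Hilbert space $\HH$, with finite Morse index $\ind Q$ and invertible associated operator. Let $\iota:\HH\to\CC$ be a compact linear map. The \emph{Green operator} $G:\CC\to\CC$ of $Q$ is defined by $Gf:=\iota w$, where $w\in\HH$ solves $Q(w,\cdot)=\langle f,\iota\,\cdot\,\rangle$. It is symmetric. We make two assumptions, where $c\in(0,1]$ is a constant.
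\begin{itemize}
\item[(G1)] $\|Gf\|_{3,\ell}\leq\Theta\|f\|_{3/2,\ell}$ for all $f\in\CC$.
\item[(G2)] There are $f_1,f_2$ normalized in a window $\WW$ such that $\langle Gf_1,f_2\rangle\geq c\,\Theta$.
\end{itemize}

\begin{Lemma}
\label{l:index}
Under these assumptions there are a sign $s\in\{1,-1\}$ and weights $a_j\geq0$, for $j\in\WW$, such that
\begin{equation}
\label{e:weights}
\sum_{j\in\WW}a_j^3\leq\lambda^3,\qquad\text{where }\lambda:=\frac{8}{c\,\Theta},
\end{equation}
and the following holds. Let $a$ be the function on $\T$ equal to $a_j$ on $[j,j+1)$ for $j\in\WW$, and to zero elsewhere. If a continuous quadratic form $\widetilde Q$ on $\HH$ satisfies
\begin{equation}
\label{e:comparison}
s\big(\widetilde Q(w)-Q(w)\big)\leq\langle(e-a)\,\iota w,\iota w\rangle\qquad\forall w\in\HH,
\end{equation}
for some $e\in C^0(\T,\R)$ with $\|e\|_{3,\ell}\leq c/(32\,\Theta)$, then $\ind\widetilde Q\neq\ind Q$.
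\end{Lemma}

\begin{proof}
The functions $f_\pm=\frac12(f_1\pm f_2)$ are normalized in $\WW$, and
\[
\langle Gf_+,f_+\rangle-\langle Gf_-,f_-\rangle=\langle Gf_1,f_2\rangle.
\]
Hence one of them, which we call $f$, satisfies $s\langle Gf,f\rangle\geq c\,\Theta/2$ for a suitable sign $s$. We set $a_j:=\lambda|f|_j^{1/2}$, so that~\eqref{e:weights} holds. For all $w\in\CC$, the Cauchy--Schwarz inequality gives
\begin{equation}
\label{e:CS}
\lambda\langle f,w\rangle^2
\leq\lambda\Big(\sum_{j\in\WW}|f|_j^{3/2}\Big)\Big(\sum_{j\in\WW}|f|_j^{1/2}\|w\|^2_{L^2(I_j)}\Big)
\leq\langle aw,w\rangle .
\end{equation}

Consider the forms $Q_\mu(w):=Q(w)+\mu s\langle e\,\iota w,\iota w\rangle$ for $\mu\in[0,1]$, which are compact perturbations of $Q$. If $w\in\ker Q_\mu$, then $\iota w=-\mu sG(e\,\iota w)$. Since $\Theta\|e\|_{3,\ell}\leq1/2$, assumption (G1) forces $\iota w=0$, and therefore $w=0$. Thus every $Q_\mu$ is invertible, and $\ind Q_1=\ind Q$.

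The Green operator $G_1$ of $Q_1$ satisfies $G_1f=Gf-sG(e\,G_1f)$. By (G1) and~\eqref{e:normalized} we obtain first $\|G_1f\|_{3,\ell}\leq4\Theta$, and then
\[
|\langle G_1f-Gf,f\rangle|\leq8\Theta^2\|e\|_{3,\ell}\leq c\,\Theta/4 .
\]
So the number $q:=\langle G_1f,f\rangle$ satisfies $\lambda sq\geq2$.

Set $Q_2(w):=Q_1(w)-s\lambda\langle f,\iota w\rangle^2$, and let $w_0$ solve $Q_1(w_0,\cdot)=\langle f,\iota\,\cdot\,\rangle$. The splitting $\HH=\R w_0\oplus\ker\langle f,\iota\,\cdot\,\rangle$ is orthogonal for both $Q_1$ and $Q_2$, and the two forms agree on the second summand. On the first one we have $Q_1(w_0)=q$, which has sign $s$, and $Q_2(w_0)=q(1-\lambda sq)$, which has sign $-s$. Therefore $\ind Q_2=\ind Q+s$.

Finally, \eqref{e:comparison} and~\eqref{e:CS} give $s(\widetilde Q-Q_2)\leq0$. If $s=1$, this implies $\ind\widetilde Q\geq\ind Q+1$. If $s=-1$, it implies $\ind\widetilde Q\leq\ind Q-1$.
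\end{proof}

\subsection{Choice of the scales}
\label{ss:scales}
Given $\alpha\in(0,1/2)$, we fix $\beta\in(2\alpha,1)$ and set $m:=\beta/\alpha>2$. We then fix $\theta,\epsilon>0$ such that $m(1-\theta)=2+3\epsilon$, and put
\[
\delta:=\Theta^{-\theta},\qquad R:=\Theta^{-1-\epsilon},\qquad F:=\Theta^{-3-2\epsilon},\qquad r_j:=(a_j/\delta)^{1/\alpha}.
\]
These numbers will bound, respectively, the H\"older norm of the perturbation, the displacement of the orbit, the force exerted on the orbit, and the width of the tube around its $j$-th cell. Suppose that $c$ is fixed and $\ell$ is large. Then $a_j\leq\lambda\leq\delta$ and $r_j\leq1$. Since $1+m>3$, inequality~\eqref{e:weights} gives
\begin{equation}
\label{e:force}
\sum_{j\in\WW}a_jr_j^\beta=\delta^{-m}\sum_{j\in\WW}a_j^{1+m}\leq\delta^{-m}\lambda^{1+m}=O(\Theta^{-3-3\epsilon})=o(F).
\end{equation}

\section{Weakly hyperbolic closed geodesics}
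\label{s:geodesics}

\subsection{The hyperbolicity length}
For $v\in SM$, let $\gamma:\R\to M$ be the geodesic with $\dot\gamma(0)=v$, and $K(t)$ the Gaussian curvature at $\gamma(t)$. The normal Jacobi fields along $\gamma$ correspond to the solutions of $A\psi=0$, where
\[
A\psi:=-\psi''-K\psi .
\]
We write $\psi^\sharp:=|\psi|+|\psi'|$.

\begin{Definition}
The \emph{hyperbolicity length} $\ell_g(v)$ is the least $\ell\in\{1,2,4,8,\dots\}$ such that
\begin{equation}
\label{e:length}
\|\psi^\sharp\|_3\leq\tfrac1{100}\,\ell^{2/3}\|A\psi\|_{3/2}
\end{equation}
for all $\psi\in C^2(\R)$ supported in an interval of length $3\ell$. If there is no such $\ell$, we set $\ell_g(v)=\infty$.\hfill\qed
\end{Definition}

\begin{Lemma}
\label{l:length}
The hyperbolicity length has the following properties.
\begin{itemize}
\item[(i)] If $\gamma$ is a hyperbolic closed geodesic, then $\ell_g(v)<\infty$.
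\item[(ii)] For each $\ell_0$, the set of pairs $(g,v)$ such that $\ell_g(v)\leq\ell_0$ is closed.
\item[(iii)] If $\ell=\ell_g(v)$ is finite, every $\psi\in C^2(\R)$ with $\psi^\sharp$ bounded satisfies
\[
\|\psi^\sharp\|_{3,\ell}\leq\tfrac12\Theta\|A\psi\|_{3/2,\ell}.
\]
In particular, no non-zero normal Jacobi field along $\gamma$ is bounded.
\end{itemize}
\end{Lemma}

\begin{proof}
If $\gamma$ is closed and hyperbolic, the Green function of $A$ on $\R$ and its derivative decay exponentially away from the diagonal. By Young's inequality there is a constant $C_\gamma$ such that $\|\psi^\sharp\|_3\leq C_\gamma\|A\psi\|_3\leq C_\gamma\|A\psi\|_{3/2}$ for all compactly supported $\psi$. This proves (i). Point (ii) holds because, for fixed $\ell$ and $\psi$, both sides of~\eqref{e:length} are continuous in $(g,v)$.

For (iii), given $i\in\Z$, choose a $C^2$ function $\chi:\R\to[0,1]$ that equals $1$ on $[i,i+\ell]$, is supported in $[i-\ell,i+2\ell]$, and satisfies $|\chi'|\leq2/\ell$ and $|\chi''|\leq6/\ell^2$. Then $|A(\chi\psi)|\leq|A\psi|+6\ell^{-1}\psi^\sharp$. By H\"older's inequality on each of the three blocks of $\ell$ cells,
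\[
\|A(\chi\psi)\|_{3/2}\leq3\|A\psi\|_{3/2,\ell}+18\,\Theta^{-1}\|\psi^\sharp\|_{3,\ell}.
\]
We apply~\eqref{e:length} to $\chi\psi$ and take the supremum over $i$, obtaining
\[
\|\psi^\sharp\|_{3,\ell}\leq\tfrac3{100}\Theta\|A\psi\|_{3/2,\ell}+\tfrac{18}{100}\|\psi^\sharp\|_{3,\ell}.
\]
The last term can be absorbed on the left. The final assertion follows, since a bounded solution of $A\psi=0$ has bounded derivative.
\end{proof}

\subsection{The perturbation}
The following is the main result of this section.

\begin{Prop}
\label{p:geodesics}
Let $0<\alpha<1/2$. Every metric on $M$ has a $C^\infty$ neighborhood $\VV$ for which there are constants $\vartheta,\ell_0>0$ with the following property. If $g\in\VV$ has a hyperbolic closed geodesic $\gamma$ with $\ell:=\ell_g(\dot\gamma(0))>\ell_0$, then there is $u\in C^\infty(M)$ such that $\|u\|_{C^{2,\alpha}}\leq\ell^{-\vartheta}$ and $e^{2u}g$ has a non-hyperbolic closed geodesic.
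\end{Prop}

The rest of the section is devoted to the proof. We take $\VV$ so small that the geometric and elliptic constants below are uniform on it. The letters $C,c$ and the symbols $O(\cdot)$, $o(\cdot)$ refer to bounds that depend only on $\alpha$ and $\VV$. In particular, they do not depend on $\gamma$ or on its length. We always assume that $\ell$ is large.

Let $T\geq10\ell$ be an even multiple of the length of $\gamma$, so that a unit normal field $n$ along $\gamma$ is $T$-periodic. We apply Section~\ref{ss:index} with $\T=\R/T\Z$, $d=1$, $\HH=H^1(\T)$, the inclusion $\iota:\HH\to\CC$, and the index form
\[
Q(\psi)=\int_\T\big(\psi'^2-K\psi^2\big)\,dt .
\]
This form is invertible since $\gamma$ is hyperbolic. Its Green operator is $G=A^{-1}$.

\begin{Lemma}
\label{l:green}
The operator $G$ satisfies \textnormal{(G1)} and \textnormal{(G2)}, with a uniform constant $c$.
\end{Lemma}

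\begin{proof}
Condition (G1) follows from Lemma~\ref{l:length}(iii). By the minimality of $\ell$, inequality~\eqref{e:length} fails for $\ell/2$. So there is $\psi$ supported in an interval of length $3\ell/2$ such that $\|A\psi\|_{3/2}=1$ and $\|\psi^\sharp\|_3\geq\Theta/200$. On each cell we have the interpolation inequality
\[
|\psi^\sharp|_j\leq C\big(\|\psi\|_{L^3(I_j)}+|A\psi|_j\big).
\]
Hence $\|\psi^\sharp\|_3\leq C(\|\psi\|_{L^3}+1)$, and since $\Theta$ is large, $\|\psi^\sharp\|_3\leq2C\|\psi\|_{L^3}$. The $T$-periodic extensions of
\[
f_1:=A\psi,\qquad f_2:=|\psi|\psi/\|\psi^\sharp\|_3^2
\]
are normalized in a common window $\WW$, and $Gf_1$ is the periodic extension of $\psi$. Therefore $\langle Gf_1,f_2\rangle=\|\psi\|_{L^3}^3/\|\psi^\sharp\|_3^2\geq c\,\Theta$.
\end{proof}

Lemma~\ref{l:index} now provides the sign $s$, the weights $a_j$, and the function $a$. We use the scales of Section~\ref{ss:scales}. Consider the ball
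\[
\BB:=\big\{\xi\in C^1(\T,\R)\ \big|\ \|\xi^\sharp\|_{3,\ell}\leq R\big\},
\]
whose elements define the closed curves $\gamma_\xi(t):=\exp_{\gamma(t)}(\xi(t)n(t))$. We associate a conformal factor to each of these curves.

\begin{Lemma}
\label{l:potential}
There is a continuous map $\BB\to C^\infty(M)$, $\xi\mapsto u_\xi$, such that
\[
\|u_\xi\|_{C^1}\leq F,\qquad\|u_\xi\|_{C^{2,\alpha}}\leq C\delta,\qquad|\Delta u_\xi+b_\xi|\leq F,
\]
where $b_\xi:M\to[0,\lambda]$ is a function satisfying $b_\xi(\gamma_\xi(t))\geq a(t)$ for all $t\in\T$.
\end{Lemma}

\begin{proof}
We denote the Riemannian distance by $d_g$, and set $\Sigma_j:=\gamma_\xi([j,j+1])$ and
\[
b_\xi(x):=\max_{j\in\WW}\big(a_j-\delta\,d_g(x,\Sigma_j)^\alpha\big)_+ .
\]
This function takes values in $[0,\lambda]$, satisfies $b_\xi\circ\gamma_\xi\geq a$, and has $\alpha$-H\"older seminorm at most $\delta$. It depends continuously on $\xi$ in the uniform norm. Moreover $b_\xi\leq\sum_ja_j\mathbf 1_{U_j}$, where $U_j$ is the $r_j$-neighborhood of $\Sigma_j$.

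The arc $\Sigma_j$ is a union of a bounded number of graphs of slope at most $1$ in Fermi charts. Therefore every ball $B(x,\rho)$ satisfies
\[
\area(U_j\cap B(x,\rho))\leq C\rho\min\{\rho,r_j\}.
\]
Summing over dyadic values of $\rho$, we obtain, whenever $r_j>0$,
\begin{equation}
\label{e:tube}
\int_{U_j}\frac{dy}{d_g(x,y)}\leq Cr_j(1+|\log r_j|)\leq Cr_j^\beta\qquad\forall x\in M .
\end{equation}

Let $\bar b_\xi$ be the average of $b_\xi$, and $w_\xi$ the solution with zero average of
\[
-\Delta w_\xi=b_\xi-\bar b_\xi .
\]
Schauder's estimate gives $\|w_\xi\|_{C^{2,\alpha}}\leq C\delta$. The Green function of the Laplacian and its gradient are bounded by $C/d_g(x,y)$, see \cite[Ch.~4]{Aub98}. Hence~\eqref{e:tube} and~\eqref{e:force} imply
\[
\|w_\xi\|_{C^1}+\bar b_\xi\leq C\sum_{j\in\WW}a_jr_j^\beta=o(F).
\]

Finally, we obtain $u_\xi$ from $w_\xi$ by convolution in charts, with a parameter independent of $\xi$. This operation is continuous from $C^0$ to $C^\infty$, and bounded on $C^{2,\alpha}$ uniformly in the parameter. Since the functions $w_\xi$ are bounded in $C^{2,\alpha}$, we can choose the parameter so that $\|u_\xi-w_\xi\|_{C^2}=o(F)$.
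\end{proof}

For $(\tau,\xi)\in[0,1]\times\BB$, we set
\[
g_{\tau,\xi}:=e^{2\tau su_\xi}g .
\]
We look for curves that are geodesics of their own metric.

\begin{Lemma}
\label{l:continuum}
There is a connected set $\ZZ\subset[0,1]\times\BB$, containing $(0,0)$ and a point with $\tau=1$, such that $\gamma_\xi$ is a reparametrized closed geodesic of $g_{\tau,\xi}$ for all $(\tau,\xi)\in\ZZ$.
\end{Lemma}

\begin{proof}
The pullback of $g$ by the map $(t,y)\mapsto\exp_{\gamma(t)}(y\,n(t))$ has the form $h^2dt^2+dy^2$ for $|y|$ small, where
\[
h=1+O(y^2),\qquad h_t=O(y^2),\qquad h_y=-K(t)y+O(y^2).
\]
The $g$-geodesic curvature of $\gamma_\xi$, with respect to the unit normal $\nu$ close to $\partial_y$, is
\[
k=\frac{h\xi''-h^2h_y-2h_y\xi'^2-h_t\xi'}{(h^2+\xi'^2)^{3/2}} .
\]
The curve is a reparametrized geodesic of $g_{\tau,\xi}$ if and only if $k=\tau s\,\partial_\nu u_\xi$. Solving for $\xi''$, we rewrite this equation as $A\xi=E(\tau,\xi)$, where
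\[
E(\tau,\xi):=-\big(hh_y+K\xi\big)-\frac{2h_y\xi'^2+h_t\xi'+(h^2+\xi'^2)^{3/2}\,\tau s\,\partial_\nu u_\xi}{h}.
\]
The map $E:[0,1]\times\BB\to C^0(\T,\R)$ is continuous, and satisfies the pointwise bound
\[
|E(\tau,\xi)|\leq C\big((\xi^\sharp)^2+\tau F\big).
\]

Set $\Psi(\tau,\xi):=G\,E(\tau,\xi)$. By Lemma~\ref{l:length}(iii),
\begin{equation}
\label{e:ball}
\|\Psi(\tau,\xi)^\sharp\|_{3,\ell}\leq C\Theta\big(\|\xi^\sharp\|_{3,\ell}^2+\tau\Theta F\big)\leq C\Theta^{-1-2\epsilon}\leq R/2 .
\end{equation}
The image of $\Psi$ is bounded in $C^2$, and therefore relatively compact in $C^1$. Theorem~\ref{t:LS} provides a connected set $\ZZ$ of fixed points meeting $\{\tau=0\}$ and $\{\tau=1\}$. For $\tau=0$, the first inequality in~\eqref{e:ball} shows that a fixed point satisfies $\|\xi^\sharp\|_{3,\ell}\leq C\Theta R\,\|\xi^\sharp\|_{3,\ell}$. Since $\Theta R=o(1)$, it must be $\xi=0$.
\end{proof}

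\begin{proof}[Proof of Proposition~\ref{p:geodesics}]
For $(\tau,\xi)\in\ZZ$, let $\sigma(t)$ be the speed of $\gamma_\xi$ and $\widehat K(t)$ the Gaussian curvature at $\gamma_\xi(t)$, both with respect to $g_{\tau,\xi}$. In the parameter $t$, the index form of this closed geodesic is
\[
Q_{\tau,\xi}(\psi)=\int_\T\big(\sigma^{-1}\psi'^2-\sigma\widehat K\psi^2\big)\,dt,\qquad\psi\in\HH .
\]
It depends continuously on $(\tau,\xi)$, and $Q_{0,0}=Q$.

We claim that $\ind Q_{1,\xi}\neq\ind Q$ for $(1,\xi)\in\ZZ$. We have
\[
\sigma=e^{su_\xi}(h^2+\xi'^2)^{1/2}=1+O(F+R^2),
\]
so that $|\sigma^{-1}-1|\leq\Theta^{-2}$. The curvature of a metric $e^{2u}g$ is $e^{-2u}(K_g-\Delta u)$, where $K_g$ is the curvature of $g$. Since $K_g$ is Lipschitz, Lemma~\ref{l:potential} gives
\[
\frac{\sigma(t)\widehat K(t)}{1+s\Theta^{-2}}=K(t)+s\,b_\xi(\gamma_\xi(t))+O\big(|\xi(t)|+\Theta^{-2}\big).
\]
Consider the form $\widetilde Q:=Q_{1,\xi}/(1+s\Theta^{-2})$, which has the same index as $Q_{1,\xi}$. Its coefficient of $\psi'^2$ is at most $1$ if $s=1$, and at least $1$ if $s=-1$. Since $b_\xi\circ\gamma_\xi\geq a$, we conclude that $\widetilde Q$ satisfies~\eqref{e:comparison} with $e:=C(|\xi|+\Theta^{-2})$. Moreover
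\[
\|e\|_{3,\ell}\leq C\big(R+\Theta^{-3/2}\big)=o(\Theta^{-1}).
\]
The claim follows from Lemma~\ref{l:index}.

If all the forms $Q_{\tau,\xi}$ were non-degenerate, their index would be constant on the connected set $\ZZ$. So one of them is degenerate. The corresponding closed geodesic of $g_{\tau,\xi}$ has a non-zero periodic normal Jacobi field, and is not hyperbolic. Finally, the function $u:=\tau su_\xi$ satisfies $\|u\|_{C^{2,\alpha}}\leq C\Theta^{-\theta}\leq\ell^{-\theta/2}$.
\end{proof}

\section{Weakly hyperbolic periodic points}
\label{s:maps}

Let $(N,\omega)$ be a closed symplectic manifold of dimension $d$, equipped with the metric of a compatible almost complex structure. We consider symplectic diffeomorphisms $\varphi$ in a small $C^\infty$ neighborhood $\VV$ of a given one, and fix $L\geq1$ such that $\|d\varphi\|\leq L$ for all $\varphi\in\VV$. The conventions on the constants are those of Section~\ref{s:geodesics}.

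\subsection{The hyperbolicity length}
For $x\in N$ we set $x_i:=\varphi^i(x)$. On sequences $v=(v_i)_{i\in\Z}$ with $v_i\in T_{x_i}N$, we define
\[
(Dv)_i:=v_i-d\varphi(x_{i-1})v_{i-1}.
\]
Let $\ell_\varphi(x)$ be the least $\ell\in\{1,2,4,\dots\}$ such that
\begin{equation}
\label{e:length_maps}
\|v\|_3\leq\tfrac1{100L}\,\ell^{2/3}\|Dv\|_{3/2}
\end{equation}
for all $v$ supported on $3\ell$ consecutive integers, or $\infty$ if there is none. This number is constant along orbits.

\begin{Lemma}
\label{l:length_maps}
The number $\ell_\varphi(x)$ is finite at hyperbolic periodic points, and the condition $\ell_\varphi(x)\leq\ell_0$ is closed in $(\varphi,x)$. If $\ell=\ell_\varphi(x)$ is finite, every bounded sequence $v$ satisfies $\|v\|_{3,\ell}\leq\frac12\Theta\|Dv\|_{3/2,\ell}$.
\end{Lemma}

\begin{proof}
The first two assertions are proved as in Lemma~\ref{l:length}. For the third one, let $\chi$ be equal to $1$ on $\ell$ consecutive integers and decrease to $0$ with slope $1/\ell$ on both sides. Then $|D(\chi v)_i|\leq|(Dv)_i|+L\ell^{-1}|v_{i-1}|$, and so
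\[
\|D(\chi v)\|_{3/2}\leq3\|Dv\|_{3/2,\ell}+3L\Theta^{-1}\|v\|_{3,\ell}.
\]
We apply~\eqref{e:length_maps} to $\chi v$ and absorb the last term as before.
\end{proof}

\subsection{The perturbation}
We fix a Weinstein identification of a neighborhood of the diagonal of $N\times N$ with a neighborhood of the zero section of $T^*N$, and denote by $\pi(y,y')\in N$ the base point of a pair $(y,y')$. For a $C^2$ small function $H$ on $N$, the graph of $dH$ is the graph of a symplectic diffeomorphism $\Gamma_H$. The distance between $y$ and $\Gamma_H(y)$ is $O(\|H\|_{C^1})$, and the $C^{1,\alpha}$ distance between $\Gamma_H$ and the identity is $O(\|H\|_{C^{2,\alpha}})$.

In a Darboux chart, where $\omega(v,w)=Jv\cdot w$, the pair corresponding to a covector $(z,p)$ satisfies $\pi(y,y')=z$ and $y'-y=\pm Jp+O(|p|^2)$. We choose the convention giving the positive sign. Differentiating along the graph $p=dH(z)$, we obtain
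\begin{equation}
\label{e:generating}
d\Gamma_H(y)=I+J\Hess H\big(\pi(y,\Gamma_H(y))\big)+O\big(\|H\|_{C^1}+\|H\|_{C^2}^2\big).
\end{equation}

\begin{Prop}
\label{p:maps}
Let $0<\alpha<1/2$. There are $\vartheta,\ell_0>0$ with the following property. If $x$ is a hyperbolic periodic point of $\varphi\in\VV$ with $\ell:=\ell_\varphi(x)>\ell_0$, then there is $H\in C^\infty(N)$ such that $\|H\|_{C^{2,\alpha}}\leq\ell^{-\vartheta}$ and $\Gamma_H\circ\varphi$ has a non-hyperbolic periodic point at distance at most $\ell^{-\vartheta}$ from $x$.
\end{Prop}

\begin{proof}
Let $T\geq10\ell$ be a period of $x$, and $\T=\Z/T\Z$. For $i\in\T$ we choose Darboux charts $\Phi_i$, with uniform size and bounds, such that $\Phi_i(0)=x_i$ and $d\Phi_i(0)$ is unitary. Let $A_i$ be the symplectic matrix representing $d\varphi(x_i)$. The operator $(Dv)_i=v_i-A_{i-1}v_{i-1}$ is invertible on $\CC=(\R^d)^\T$.\vspace{3pt}

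\emph{Step 1: the quadratic form.} For $f\in\CC$, we set $v:=D^{-1}Jf$ and
\[
(Gf)_i:=\tfrac12\big(v_i+A_{i-1}v_{i-1}\big)=v_i-\tfrac12Jf_i .
\]
If $v'$ corresponds to another $f'\in\CC$, then
\[
\omega(v_i,v_i')-\omega(v_{i-1},v_{i-1}')=(Gf)_i\cdot f_i'-f_i\cdot(Gf')_i .
\]
Summing over $i$, we see that $G$ is symmetric. On $\HH:=\CC\times\CC$ we consider
\[
Q(f,q):=2\langle f,q\rangle-\langle Gf,f\rangle,\qquad\iota(f,q):=q .
\]
The form $Q$ is invertible, and its Green operator is $G$.

For small symmetric matrices $S=(S_i)_{i\in\T}$, we set
\[
Q_S(f,q):=Q(f,q)-\langle Sq,q\rangle,\qquad\Cay(S_i):=(I-\tfrac12JS_i)^{-1}(I+\tfrac12JS_i).
\]
The Cayley transform $\Cay(S_i)=I+JS_i+O(|S_i|^2)$ parametrizes the symplectic matrices near $I$. A non-zero element of $\ker Q_S$ satisfies $f=Sq$ and $q=Gf$. Then $v=D^{-1}Jf$ is a non-zero $T$-periodic solution of
\begin{equation}
\label{e:cocycle}
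v_i=\Cay(S_i)A_{i-1}v_{i-1}.
\end{equation}

Condition (G1) follows from Lemma~\ref{l:length_maps}. Since~\eqref{e:length_maps} fails for $\ell/2$, there is $v$ supported on $3\ell/2$ consecutive integers with $\|Dv\|_{3/2}=1$ and $\|v\|_3\geq\Theta/(200L)$. The periodic extensions of $f_1:=-JDv$ and $f_2:=|v|v/\|v\|_3^2$ are normalized in a common window $\WW$, and $\langle Gf_1,f_2\rangle\geq\|v\|_3-\frac12$. So (G2) holds too. Let $s$, $a_j$, and $a$ be given by Lemma~\ref{l:index}. We use the scales of Section~\ref{ss:scales}.\vspace{3pt}

\emph{Step 2: almost convex functions.} For each tuple $z=(z_j)_{j\in\WW}$ of points of $N$ we construct $H_z\in C^\infty(N)$, depending continuously on $z$, such that
\begin{equation}
\label{e:convex}
\begin{gathered}
\|H_z\|_{C^1}\leq F,\qquad\|H_z\|_{C^2}\leq C\lambda,\qquad\|H_z\|_{C^{2,\alpha}}\leq C\delta,\\
\Hess H_z\geq-F\ \text{ on }N,\qquad\Hess H_z(z_j)\geq2a_j-F\quad\forall j\in\WW .
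\end{gathered}
\end{equation}
Here the Hessian is the Riemannian one. Fix a finite atlas with bounded coordinates $y_k^1,\dots,y_k^d$ and a subordinate partition of unity $\rho_k$. Fix also functions $\tilde\rho_k:N\to[0,1]$ that are compactly supported in the $k$-th chart and equal to $1$ on the support of $\rho_k$. For $t\in\R$, set
\[
b_k^\nu(t):=\max_{j\in\WW}\big(\tilde\rho_k(z_j)a_j-\delta\,|t-y_k^\nu(z_j)|^\alpha\big)_+ ,
\]
where the $j$-th term is zero if $z_j$ is not in the chart. These functions take values in $[0,\lambda]$, have H\"older seminorm at most $\delta$, and have integral at most $2\sum_ja_jr_j$, which is $o(F)$ by~\eqref{e:force}. Let $h_k^\nu$ solve $(h_k^\nu)''=b_k^\nu$ with zero initial conditions. The function $w:=\sum_{k,\nu}\rho_k\,h_k^\nu(y_k^\nu)$ has $C^1$ norm $o(F)$, and
\[
\Hess w=\sum_{k,\nu}\rho_k\,b_k^\nu(y_k^\nu)\,dy_k^\nu\otimes dy_k^\nu+o(F).
\]
The sum is non-negative everywhere, and is bounded from below at $z_j$ by a fixed multiple of $a_j$. We obtain $H_z$ by multiplying $w$ by a fixed constant and smoothing it as in Lemma~\ref{l:potential}.\vspace{3pt}

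\emph{Step 3: the fixed points.} Let $\BB:=\{\xi\in\CC\mid\|\xi\|_{3,\ell}\leq R\}$. For $\xi\in\BB$, we set
\[
z_i(\xi):=\pi\big(\varphi(\Phi_{i-1}(\xi_{i-1})),\Phi_i(\xi_i)\big),\qquad\varphi_{\tau,\xi}:=\Gamma_{\tau sH_{z(\xi)}}\circ\varphi .
\]
The points $\Phi_i(\xi_i)$ form an orbit of $\varphi_{\tau,\xi}$ if and only if $D\xi=E(\tau,\xi)$, where
\[
E(\tau,\xi)_i:=\Phi_i^{-1}\circ\varphi_{\tau,\xi}\circ\Phi_{i-1}(\xi_{i-1})-A_{i-1}\xi_{i-1}=O\big(|\xi_{i-1}|^2+\tau F\big).
\]
By Lemma~\ref{l:length_maps}, the map $\Psi:=D^{-1}E$ obeys the estimate~\eqref{e:ball}, with $\xi$ and $\Psi$ in place of $\xi^\sharp$ and $\Psi^\sharp$. As in Lemma~\ref{l:continuum}, we obtain a connected set $\ZZ$ of fixed points containing $(0,0)$ and a point with $\tau=1$.\vspace{3pt}

\emph{Step 4: the index.} For $(\tau,\xi)\in\ZZ$, the differential of $\varphi_{\tau,\xi}$ along its periodic orbit has the form~\eqref{e:cocycle} for unique small symmetric matrices $S_i$. They depend continuously on $(\tau,\xi)$ and vanish at $(0,0)$. Since $\Phi_i(\xi_i)$ is the image of $\varphi(\Phi_{i-1}(\xi_{i-1}))$ under $\Gamma_{\tau sH_{z(\xi)}}$, the base point in~\eqref{e:generating} is exactly $z_i(\xi)$. Hence, in the chart $\Phi_i$,
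\[
S_i=\tau s\Hess H_{z(\xi)}(z_i(\xi))+O\big(|\xi_{i-1}|+\Theta^{-2}\big).
\]
The Euclidean and Riemannian Hessians differ by $O(F)$, and the two metrics differ by a factor $1+O(R)$ at $z_i(\xi)$. For $\tau=1$, the bounds~\eqref{e:convex} therefore give $sS_i\geq(a(i)-e_i)I$, where $e_i:=C(|\xi_{i-1}|+\Theta^{-2})$ satisfies $\|e\|_{3,\ell}=o(\Theta^{-1})$. By Lemma~\ref{l:index}, we have $\ind Q_S\neq\ind Q$.

It follows that $Q_S$ is degenerate at some $(\tau,\xi)\in\ZZ$. Then~\eqref{e:cocycle} has a non-zero periodic solution, and the periodic point $\Phi_0(\xi_0)$ of $\varphi_{\tau,\xi}$ is not hyperbolic. Its distance from $x$ is $O(R)$, and the proposition holds with $\vartheta=\theta/2$.
\end{proof}

\section{Proofs of the main theorems}
\label{s:proofs}

\subsection{Geodesic flows}

\begin{proof}[Proof of Theorem~\ref{mt:dichotomy}]
Assume that $g$ has a $C^{2,\alpha}$ open neighborhood $\UU$ containing no metric with an elliptic closed geodesic. We must show that its geodesic flow is Anosov. By Lemma~\ref{l:trace}, all closed geodesics of all metrics in $\UU$ are hyperbolic.

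Let $\VV$, $\vartheta$, and $\ell_0$ be given by Proposition~\ref{p:geodesics} for $g$. After shrinking $\VV$ and increasing $\ell_0$, we have $e^{2u}g'\in\UU$ whenever $g'\in\VV$ and $\|u\|_{C^{2,\alpha}}\leq\ell_0^{-\vartheta}$. The proposition then implies that, for every $g'\in\VV$,
\begin{equation}
\label{e:uniform}
\ell_{g'}(v)\leq\ell_0
\end{equation}
for all vectors $v$ on closed orbits. By Lemma~\ref{l:length}(ii), this inequality extends to the closure of the union of the closed orbits. By Lemma~\ref{l:length}(iii) and Theorem~\ref{t:criterion}, this closure is uniformly hyperbolic.

Theorem~\ref{t:KS} now provides a sequence $g_n\in\VV$ of metrics with Anosov geodesic flow converging to $g$ in the $C^\infty$ topology. The closed orbits of a volume-preserving Anosov flow are dense, so~\eqref{e:uniform} holds for all unit vectors of $g_n$. Passing to the limit, we obtain $\ell_g(v)\leq\ell_0$ for all $v\in SM$. Hence $g$ has no non-zero bounded normal Jacobi field. Recurrent points are dense in $SM$, and Theorem~\ref{t:criterion} shows that the geodesic flow of $g$ is Anosov.
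\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt:stability}]
Condition (i) is $C^2$ open, and it implies the other ones by \cite{Ano67}. Moreover, (v) implies (iv). Assume that (i) fails. By Theorem~\ref{mt:dichotomy}, every $C^{2,\alpha}$ open neighborhood $\UU$ of $g$ contains a metric with an elliptic closed geodesic $\gamma$. In particular (ii) fails.

For (iv) we argue as in \cite{KS22}. By a theorem of Klingenberg--Takens \cite{KT72}, a further $C^\infty$ small perturbation of the metric turns the Poincar\'e map of $\gamma$ into a non-resonant twist map. Moser's theorem \cite{Mos62} then provides invariant solid tori around the closed orbit, and the flow is not transitive.

Finally, suppose that (iii) holds. Lemma~\ref{l:trace} gives a path $g_\mu\in\UU$ along which $\gamma$ is elliptic, with strictly monotone trace. The set $\UU$ also contains a Kupka--Smale metric, which has only countably many closed orbits. For each $\mu$, an orbit equivalence sends the closed orbit of $\gamma$ to one of them. Hence there are two distinct values of $\mu$ for which the germs of the Poincar\'e maps of $\gamma$ are topologically conjugate, up to inversion. By Naishul's theorem \cite{Nai82,GLP96}, two topologically conjugate area-preserving germs with elliptic fixed points have the same rotation angle up to sign. The two traces are thus equal, which is a contradiction.
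\end{proof}

\subsection{Symplectic diffeomorphisms}

\begin{proof}[Proof of Theorem~\ref{mt:symplectic}]
By Proposition~\ref{p:maps}, the function $\ell_\varphi$ is bounded on the periodic points of $\varphi$. By Lemma~\ref{l:length_maps}, it is bounded on their closure, and no non-zero orbit of $d\varphi$ over this closure is bounded. We conclude with Theorem~\ref{t:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt:Newhouse}]
Assume that no diffeomorphism in a $C^{1,\alpha}$ open neighborhood $\UU$ of $\varphi$ has an elliptic periodic point in $O$. By Lemma~\ref{l:trace}, all periodic points in $O$ of all elements of $\UU$ are hyperbolic. Let $O'$ be a non-empty open set with closure in $O$. By Proposition~\ref{p:maps}, there are $\ell_0$ and a $C^\infty$ neighborhood $\VV$ of $\varphi$ such that $\ell_{\varphi'}(x)\leq\ell_0$ for all $\varphi'\in\VV$ and all periodic points $x\in O'$ of $\varphi'$.

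By Theorem~\ref{t:closing}(i), $\varphi$ is a $C^\infty$ limit of diffeomorphisms with dense periodic points. Lemma~\ref{l:length_maps} then gives $\ell_\varphi\leq\ell_0$ on $O'$, and therefore on the closure $\Lambda$ of $\bigcup_{n\in\Z}\varphi^n(O')$. Recurrent points are dense in $\Lambda$, so $\Lambda$ is hyperbolic by Theorem~\ref{t:criterion}. Since $\Lambda$ has positive area, $\varphi$ is Anosov by Theorem~\ref{t:closing}(ii). This proves the main assertion.

For point (i), let $(O_k)$ be a countable basis of non-empty open sets of $N$. In the closure of the space of smooth symplectic diffeomorphisms, which is a Baire space, consider the maps that are Anosov or have an elliptic periodic point in $O_k$. They form an open set, which is dense by what we just proved. It suffices to intersect these sets over $k$.

Point (ii) follows from Lemma~\ref{l:trace} and Naishul's theorem as in the proof of Theorem~\ref{mt:stability}, since the symplectic diffeomorphisms with countably many periodic points are $C^\infty$ dense \cite{Rob70}.
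\end{proof}

\begin{thebibliography}{CKMS22}

\bibitem[AM24]{AM24} M.~R.~R. Alves and M.~Mazzucchelli, \emph{From curve shortening to flat link stability and Birkhoff sections of geodesic flows}, arXiv:2408.11938.

\bibitem[Ano67]{Ano67} D.~V. Anosov, \emph{Geodesic flows on closed Riemannian manifolds of negative curvature}, Trudy Mat. Inst. Steklov \textbf{90} (1967).

\bibitem[AI16]{AI16} M.~Asaoka and K.~Irie, \emph{A $C^\infty$ closing lemma for Hamiltonian diffeomorphisms of closed surfaces}, Geom. Funct. Anal. \textbf{26} (2016).

\bibitem[Aub98]{Aub98} T.~Aubin, \emph{Some nonlinear problems in Riemannian geometry}, Springer, 1998.

\bibitem[AMB92]{AMB92} S.~Aubry, R.~S. MacKay, and C.~Baesens, \emph{Equivalence of uniform hyperbolicity for symplectic twist maps and phonon gap for Frenkel--Kontorova models}, Phys. D \textbf{56} (1992).

\bibitem[BTZ82]{BTZ82} W.~Ballmann, G.~Thorbergsson, and W.~Ziller, \emph{Closed geodesics on positively curved manifolds}, Ann. of Math. \textbf{116} (1982).

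\bibitem[BV04]{BV04} J.~Bochi and M.~Viana, \emph{Lyapunov exponents: how frequently are dynamical systems hyperbolic?}, Modern dynamical systems and applications, Cambridge Univ. Press, 2004.

\bibitem[CFS77]{CFS77} R.~C. Churchill, J.~Franke, and J.~Selgrade, \emph{A geometric criterion for hyperbolicity of flows}, Proc. Amer. Math. Soc. \textbf{62} (1977).

\bibitem[CDHR22]{CDHR22} V.~Colin, P.~Dehornoy, U.~Hryniewicz, and A.~Rechtman, \emph{Generic properties of $3$-dimensional Reeb flows: Birkhoff sections and entropy}, arXiv:2202.01506.

\bibitem[CKMS22]{CKMS22} G.~Contreras, G.~Knieper, M.~Mazzucchelli, and B.~H. Schulz, \emph{Surfaces of section for geodesic flows of closed surfaces}, arXiv:2204.11977.

\bibitem[CM22]{CM22} G.~Contreras and M.~Mazzucchelli, \emph{Existence of Birkhoff sections for Kupka--Smale Reeb flows of closed contact $3$-manifolds}, Geom. Funct. Anal. \textbf{32} (2022).

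\bibitem[CM24]{CM24} G.~Contreras and M.~Mazzucchelli, \emph{Proof of the $C^2$-stability conjecture for geodesic flows of closed surfaces}, Duke Math. J. \textbf{173} (2024).

\bibitem[CO04]{CO04} G.~Contreras and F.~Oliveira, \emph{$C^2$ densely the $2$-sphere has an elliptic closed geodesic}, Ergodic Theory Dynam. Systems \textbf{24} (2004).

\bibitem[CP02]{CP02} G.~Contreras and G.~P. Paternain, \emph{Genericity of geodesic flows with positive topological entropy on $S^2$}, J. Differential Geom. \textbf{61} (2002).

\bibitem[CGPZ21]{CGPZ21} D.~Cristofaro-Gardiner, R.~Prasad, and B.~Zhang, \emph{Periodic Floer homology and the smooth closing lemma for area-preserving surface diffeomorphisms}, arXiv:2110.02925.

\bibitem[EH21]{EH21} O.~Edtmair and M.~Hutchings, \emph{PFH spectral invariants and $C^\infty$ closing lemmas}, arXiv:2110.02463.

\bibitem[Fra71]{Fra71} J.~Franks, \emph{Necessary conditions for stability of diffeomorphisms}, Trans. Amer. Math. Soc. \textbf{158} (1971).

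\bibitem[GLP96]{GLP96} J.-M. Gambaudo, P.~Le Calvez, and \'E.~P\'ecou, \emph{Une g\'en\'eralisation d'un th\'eor\`eme de Naishul}, C. R. Acad. Sci. Paris \textbf{323} (1996).

\bibitem[Grj79]{Grj79} A.~I. Grjuntal, \emph{The existence of convex spherical metrics all of whose closed nonselfintersecting geodesics are hyperbolic}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{43} (1979).

\bibitem[Hay97]{Hay97} S.~Hayashi, \emph{Connecting invariant manifolds and the solution of the $C^1$ stability and $\Omega$-stability conjectures for flows}, Ann. of Math. \textbf{145} (1997).

\bibitem[Her98]{Her98} M.~Herman, \emph{Some open problems in dynamical systems}, Proceedings of the International Congress of Mathematicians, Vol.~II, Berlin, 1998.

\bibitem[Kli74]{Kli74} W.~Klingenberg, \emph{Riemannian manifolds with geodesic flow of Anosov type}, Ann. of Math. \textbf{99} (1974).

\bibitem[KT72]{KT72} W.~Klingenberg and F.~Takens, \emph{Generic properties of geodesic flows}, Math. Ann. \textbf{197} (1972).

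\bibitem[KS22]{KS22} G.~Knieper and B.~H. Schulz, \emph{Geodesic Anosov flows, hyperbolic closed geodesics and stable ergodicity}, preprint, 2022.

\bibitem[LS34]{LS34} J.~Leray and J.~Schauder, \emph{Topologie et \'equations fonctionnelles}, Ann. Sci. \'Ecole Norm. Sup. \textbf{51} (1934).

\bibitem[Ma\~n87]{Man87} R.~Ma\~n\'e, \emph{A proof of the $C^1$ stability conjecture}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{66} (1987).

\bibitem[Mat68]{Mat68} J.~N. Mather, \emph{Characterization of Anosov diffeomorphisms}, Indag. Math. \textbf{30} (1968).

\bibitem[Mos62]{Mos62} J.~Moser, \emph{On invariant curves of area-preserving mappings of an annulus}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1962).

\bibitem[Nai82]{Nai82} V.~A. Naishul, \emph{Topological invariants of analytic and area-preserving mappings and their application to analytic differential equations in $\mathbb C^2$ and $\mathbb{CP}^2$}, Trudy Moskov. Mat. Obshch. \textbf{44} (1982).

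\bibitem[New77]{New77} S.~E. Newhouse, \emph{Quasi-elliptic periodic points in conservative dynamical systems}, Amer. J. Math. \textbf{99} (1977).

\bibitem[PS70]{PS70} J.~Palis and S.~Smale, \emph{Structural stability theorems}, Global Analysis, Proc. Sympos. Pure Math. \textbf{14}, Amer. Math. Soc., 1970.

\bibitem[Poi05]{Poi05} H.~Poincar\'e, \emph{Sur les lignes g\'eod\'esiques des surfaces convexes}, Trans. Amer. Math. Soc. \textbf{6} (1905).

\bibitem[Puj08]{Puj08} E.~R. Pujals, \emph{Some simple questions related to the $C^r$ stability conjecture}, Nonlinearity \textbf{21} (2008).

\bibitem[Rob70]{Rob70} R.~C. Robinson, \emph{Generic properties of conservative systems}, Amer. J. Math. \textbf{92} (1970).

\bibitem[SS74]{SS74} R.~J. Sacker and G.~R. Sell, \emph{Existence of dichotomies and invariant splittings for linear differential systems I}, J. Differential Equations \textbf{15} (1974).

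\bibitem[Sel75]{Sel75} J.~F. Selgrade, \emph{Isolated invariant sets for flows on vector bundles}, Trans. Amer. Math. Soc. \textbf{203} (1975).

\bibitem[Xia06]{Xia06} Z.~Xia, \emph{Hyperbolic invariant sets with positive measures}, Discrete Contin. Dyn. Syst. \textbf{15} (2006).

\end{thebibliography}

\end{document}
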